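\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gen}{\mathsf{g}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{The Chern--Yamabe conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

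\begin{document}

\title[The Chern--Yamabe problem in positive degree]
{The Chern--Yamabe problem in positive degree: regularized vortices and conformal classes without solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the analysis of Onsager's mean field equation with a regularized vortex, we study the conjecture in [Angella, Calamai, Spotti; Math. Res. Lett. (2017)] that every Hermitian conformal class on a compact complex manifold contains a metric of constant Chern scalar curvature. We prove that it is false in every complex dimension $n\geq2$, already for K\"ahler metrics on projective manifolds. For $n\geq3$ it fails on a $C^2$-open set of metrics. For $n\geq3$ we also find its exact range of validity up to blow-ups: it holds on all the blow-ups of a manifold if and only if the canonical bundle is pseudoeffective. The proof uses a supercritical Liouville equation with a vortex, generated by a shrinking submanifold, which drives every solution of small mass to $-\infty$ but cannot carry any mass itself.
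\end{abstract}

\maketitle

\section{Introduction}

In \cite{ACS} D. Angella, S. Calamai and C. Spotti proposed a Hermitian counterpart of the Yamabe problem, in which the Chern connection replaces the Levi-Civita connection, and conjectured that it is always solvable. The problem is governed by the sign of a conformal invariant, the Gauduchon degree, and they proved the conjecture whenever the degree is not positive. In positive degree they obtained a perturbative existence result, together with examples of existence and of non uniqueness. Later work has dealt with flows (\cite{CZ}, \cite{LM}), with symmetric and almost Hermitian examples (\cite{AP}, \cite{LU}), with the possible signs of the curvature (\cite{Ya}) and with prescribed curvature (\cite{Fu}). As far as we know, the case of positive degree has remained open. Our aim is to settle the conjecture in the negative.

\medskip

Let $X$ be a compact connected complex manifold of dimension $n\geq2$ and let $\om=i\,g_{j\bar k}\,dz^j\wedge d\bar z^k$ be a smooth Hermitian metric. We set
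\[
\Ric(\om)=-\ddb\log\det(g_{j\bar k}),\qquad S_\om=\tr_\om\Ric(\om),\qquad L_\om u=\tr_\om\ddb u .
\]
The function $S_\om$ is the Chern scalar curvature, and $S_{e^u\om}=e^{-u}(S_\om-nL_\om u)$.

\begin{conjecture}[\cite{ACS}]
For every $(X,\om)$ there exists $u\in C^\infty(X)$ such that $S_{e^u\om}$ is constant.
\end{conjecture}

We normalize the Riemannian metric of $\om$ by $|\nabla u|^2=g^{j\bar k}u_ju_{\bar k}$, and integrate functions against its volume form. Then $L_\om=\Delta+b\cdot\nabla$, where the vector field $b$ vanishes wherever $\om$ is K\"ahler. We write $s=S_\om/n$.

By \cite{Ga}, each conformal class contains a Gauduchon metric, that is one with $\pa\bar\pa\om^{n-1}=0$, which is unique up to a constant factor. Its degree is
\begin{equation}\label{degree}
\Gamma(\om)=\int_X s=c_n\int_X\Ric\wedge\,\om^{n-1},\qquad c_n>0 .
\end{equation}
In the last integral $\Ric$ can be the Ricci form of any Hermitian metric. We use this integral to define $\Gamma(\om)$ also when $\om$ is only semipositive and $\pa\bar\pa\om^{n-1}=0$. If $\Gamma(\om)>0$ the constant curvature must be positive. After a scaling we are left with the Liouville type equation
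\begin{equation}\label{CY}
-L_\om u+s=e^u\quad\text{on }X,
\end{equation}
whose solutions, for a Gauduchon metric $\om$, have mass $\int_Xe^u=\Gamma(\om)$.

\begin{theorem}\label{thm:main}
For every $n\geq2$ there exist a projective manifold $X$ of dimension $n$ and a K\"ahler metric $\om$ on $X$ such that no metric conformal to $\om$ has constant Chern scalar curvature. If $n\geq3$, they can be chosen so that the same holds for every Hermitian metric in a $C^2$-neighborhood of $\om$.
\end{theorem}

Thus for $n\geq 3$ the conjecture is not even generically true. The manifolds are blow-ups at finitely many points of $\PP^{n-1}$-bundles over curves.

\medskip

It is natural to ask how widespread this phenomenon is. By a lemma of Lamari (\cite[Lemme 3.3]{La}, see also \cite{Ya}),
\begin{equation}\label{lamari}
K_X\text{ is pseudoeffective}\iff\Gamma(\om)\leq0\text{ for every Gauduchon metric }\om .
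\end{equation}
So the existence theorem of \cite{ACS} covers all the conformal classes of $X$ exactly when the canonical bundle $K_X$ is pseudoeffective. Our second result shows that, up to blow-ups, nothing more is true. By a blow-up of $X$ we mean the result of finitely many blow-ups with smooth centers.

\begin{theorem}\label{thm:bim}
Let $X$ be a compact connected complex manifold of dimension $n\geq3$, or a compact K\"ahler surface which is not rational. The following are equivalent:
\begin{itemize}
\item[(i)] $K_X$ is pseudoeffective;
\item[(ii)] on every blow-up of $X$, every Hermitian conformal class contains a metric of constant Chern scalar curvature.
\end{itemize}
If $X$ has a K\"ahler metric of positive total scalar curvature, then {\rm (ii)} fails in the conformal class of a K\"ahler metric.
\end{theorem}

For projective $X$, condition (i) means that $X$ is not uniruled (\cite{BDPP}).

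\begin{remark}
Our method needs metrics of small positive degree, and we produce them by blowing up points. It does not decide the conjecture on $\PP^n$ itself. Rational surfaces and surfaces of class VII are not covered either.
\end{remark}

The idea of the proof comes from the work \cite{BCW} of Bartolucci, Cosentino and Wu on Onsager's vortex model. They study the planar equation
\[
-\Delta v=(\eps^2+|z|^2)^{\alpha}Ke^v,\qquad \eps\to0,
\]
in which a fixed point vortex has been regularized. We borrow their scheme, which goes back in part to \cite{BM} and \cite{BT}. First, concentration requires a minimal mass. Second, a sufficiently strong singularity forces $v\to-\infty$ away from the vortex. Third, the regularization enters the Pohozaev identity through the factor $\eps^2/(\eps^2+|z|^2)\in[0,1]$, which need only be bounded. In the plane the resulting inequalities allow the vortex to carry a whole interval of masses.

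The same weight appears in \eqref{CY}. Let $Z$ be a curve of genus at least one, with a metric $\om_Z$ of constant curvature. On a negative line bundle over $Z$ consider the metrics of Calabi type (\cite{Ca})
\[
\om_\eps=\ddb|\xi|^2+\eps^2\om_Z .
\]
By Lemma \ref{lem:model} below, the substitution $v=u+\alpha\log(\eps^2+|\xi|^2)$ turns \eqref{CY} into
\[
-\Delta_{\om_\eps}v=(\eps^2+|\xi|^2)^{-\alpha}e^v,\qquad \alpha=1-\tfrac12S_{\om_Z}\geq1 .
\]
This vortex is strong enough to force $\min u\to-\infty$. However, it now sits at the tip of a cone of real dimension four, and the Pohozaev identity allows it to carry only the mass zero. If the total mass is also too small to concentrate elsewhere, no solution can exist.

The main difficulty lies in this last step. In real dimension at least three the equation is supercritical and the planar theory of \cite{BM} is not available. We replace it with a monotonicity formula in the spirit of Pacard \cite{Pa}. Formulas of this kind for the exponential nonlinearity are known from partial regularity theory, see \cite{DL}, \cite{DH}, \cite{Wa}. We have neither stability nor an energy bound at our disposal, so we prove all that we need.

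Upper bounds on the mass from the Pohozaev identity are classical for Dirichlet problems in starshaped domains, see \cite{CLMP}. On the geometric side, ruled surfaces with a small negative section are known to obstruct extremal K\"ahler metrics (\cite{TF}), although we make no use of that obstruction.

\medskip

Here is the plan of the paper. Section \ref{sec2} contains the local estimates. In section \ref{sec3} we introduce the regularized vortex and prove that there are no solutions of small mass. Theorems \ref{thm:main} and \ref{thm:bim} are proved in sections \ref{sec4} and \ref{sec5}. Three elementary facts of complex geometry are collected in the Appendix.

\section{Concentration analysis: a monotonicity formula and its consequences}\label{sec2}

Let $\Omega$ be an open subset of a Riemannian manifold of real dimension $d\geq3$. Assume that on $\Omega$ the sectional curvatures are bounded by $A$ in absolute value and the injectivity radius is at least $1/A$. Let $u\in C^\infty(\Omega)$ satisfy
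\begin{equation}\label{ineq}
|\Delta u+e^u|\leq A(1+|\nabla u|).
\end{equation}
In this section all constants depend only on $d$ and $A$. A ball $B_r(p)\Subset\Omega$ is called admissible if $r\leq r_0$, where $r_0=r_0(d,A)<1$ is small. For such a ball, with $\sigma=|\mathbb S^{d-1}|$, we set
\[
\cE(p,r)=r^{2-d}\int_{B_r(p)}|\nabla u|^2,\qquad M(p,r)=r^{2-d}\int_{B_r(p)}e^u,
\]
\[
\bar u(p,r)=\frac1\sigma\int_{\mathbb S^{d-1}}u(\exp_p(r\vartheta))\,d\vartheta .
\]
We omit $p$ when it is fixed. The Poincar\'e and trace inequalities give
\begin{equation}\label{poincare}
\Big|\bar u(p,r)-\fint_{B_r(p)}u\Big|\leq C\cE(p,r)^{1/2},
\end{equation}
and testing \eqref{ineq} with a cut-off function gives
\begin{equation}\label{ME}
M(p,r/2)\leq C\big(1+\cE(p,r)\big)^{1/2}.
\end{equation}
We use the Pohozaev identity in its pointwise form: for any vector field $Y$,
\begin{multline}\label{poho}
\dv\Big((Yu)\nabla u+\big(e^u-\tfrac12|\nabla u|^2\big)Y\Big)\\
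=\langle\nabla_{\nabla u}Y,\nabla u\rangle+\big(e^u-\tfrac12|\nabla u|^2\big)\dv Y+(\Delta u+e^u)\,Yu .
\end{multline}

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $B_R(p)$ be admissible and $K=1+\cE(R)+M(R)$. Then for $0<r\leq R$ we have
\begin{align}
\cE(r)+M(r)&\leq CK+C\int_r^R\min\{M(\rho),1\}\,\frac{d\rho}\rho,\label{m1}\\
\sigma\big(\bar u(r)-\bar u(R)\big)&\leq\int_r^RM(\rho)\,\frac{d\rho}\rho+CK,\label{m2}\\
\int_r^RM(\rho)\,\frac{d\rho}\rho&\leq2\sigma\log\frac Rr+M(r)+CK.\label{m3}
\end{align}
\end{lemma}

\begin{proof}
Put $\cF=\frac12\cE-M$ and $\mathcal R=1+\cE+M$. Let $Y=\frac12\nabla\dist(p,\cdot)^2$ and $P=Yu$. On $B_\rho$ we have $\nabla Y=I+O(\rho^2)$, and the area element of $\pa B_\rho$ is $\rho^{d-1}(1+O(\rho^2))\,d\vartheta$. Integrating \eqref{poho} over $B_\rho$ we find
\[
\frac1\rho\int_{\pa B_\rho}P^2+\rho\int_{\pa B_\rho}\big(e^u-\tfrac12|\nabla u|^2\big)
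=\int_{B_\rho}\Big(d\,e^u-\tfrac{d-2}2|\nabla u|^2\Big)+O(\rho^{d-1}\mathcal R),
\]
which is the same as
\begin{equation}\label{F1}
\cF'(\rho)=\rho^{-d}\int_{\pa B_\rho}P^2-\frac{2M(\rho)}\rho+O(\mathcal R).
\end{equation}
Integrating \eqref{ineq} over $B_\rho$ we also find
\begin{equation}\label{flux}
\frac{M(\rho)}\rho=-\rho^{-d}\int_{\pa B_\rho}P+O(\mathcal R),
\end{equation}
and therefore
\begin{equation}\label{F2}
\cF'(\rho)=\rho^{-d}\int_{\pa B_\rho}(P^2+2P)+O(\mathcal R).
\end{equation}

Since $P^2+2P\geq-1$, the identities \eqref{F1} and \eqref{F2} imply
\[
\cF'\geq-C\min\{M,1\}/\rho-C\mathcal R .
\]
Let $G=\max_{[r,R]}\cE$. We have $M\leq CK+CG^{1/2}$ on $[r,R]$, by \eqref{ME} for $\rho\leq R/2$ and trivially for $\rho\geq R/2$. Integrating $\cF'$ from a maximum point of $\cE$ up to $R$ we get
\[
\tfrac12G\leq CK+CG^{1/2}+Cr_0G+C\int_r^R\min\{M,1\}\,\frac{d\rho}\rho .
\]
For $r_0$ small this proves \eqref{m1}. In particular $\mathcal R(\rho)\leq CK+C\log(R/\rho)$, so that
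\begin{equation}\label{error}
\int_0^R\mathcal R(\rho)\,d\rho\leq CK.
\end{equation}

Next let $I(\rho)=\int_{B_\rho}|\nabla u|\leq C\rho^{d-1}\cE(\rho)^{1/2}$. By \eqref{flux} and the expansion of the area element,
\[
-\sigma\bar u'(\rho)=\frac{M(\rho)}\rho+O\big(\mathcal R+\rho^{3-d}I'(\rho)\big).
\]
An integration by parts and \eqref{error} show that $\int_r^R\rho^{3-d}I'\leq CK$, and \eqref{m2} follows.

Finally $P^2+2P\geq-2P-4$. Hence \eqref{flux} and \eqref{F2} give
\[
\cF'\geq(2M-4\sigma)/\rho-C\mathcal R .
\]
We integrate this inequality and use \eqref{error} and $\cF(R)-\cF(r)\leq K+M(r)$ to obtain \eqref{m3}.
\end{proof}

The next lemma says that a high peak over a low background is expensive.

\begin{lemma}[Energy of a peak]\label{lem:peak}
If $B_r(p)$ is admissible and $e^{u(p)}\geq16r^{-2}$, then
\[
\bar u(p,r)+2\log r\geq-C_1\big(1+\cE(p,r)\big).
\]
\end{lemma}

\begin{proof}
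We use the standard point selection argument. Let $R=r/4$ and let $p'$ be a maximum point of $(2R-\dist(p,\cdot))^2e^u$ on $\overline{B_{2R}(p)}$. The maximum is at least $4$. Thus $\delta=e^{-u(p')/2}$ satisfies $2\delta\leq2R-\dist(p,p')$, and $e^u\leq4\delta^{-2}$ on $B_\delta(p')$. It follows that $\delta\leq R$ and that
\[
M(p',\rho)\leq C\rho^2/\delta^2\quad\text{for }\rho\leq\delta .
\]
We apply Lemma \ref{lem:mono} on $B_R(p')$. Since $B_{2R}(p')\subset B_r(p)$, by \eqref{ME} we have $K\leq C(1+\cE(p,r))$. Using \eqref{m2} with inner radius tending to zero, and then \eqref{m3} with inner radius $\delta$, we obtain
\[
\sigma\big(u(p')-\bar u(p',R)\big)\leq\int_\delta^RM(p',\rho)\,\frac{d\rho}\rho+CK\leq2\sigma\log\frac R\delta+CK .
\]
As $u(p')=-2\log\delta$, this reads $\bar u(p',R)+2\log R\geq-CK$. To conclude, observe that $|\bar u(p',R)-\bar u(p,r)|\leq C\cE(p,r)^{1/2}$, by \eqref{poincare} and the Poincar\'e inequality on $B_r(p)$.
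\end{proof}

\section{Concentration analysis: the regularized vortex and the minimal mass}\label{sec3}

Let $Z$ be a compact connected complex manifold of dimension $k\geq1$. Let $\cL$ be a Hermitian holomorphic line bundle on $Z$ whose curvature form $\om_Z\in2\pi c_1(\cL)$ is K\"ahler, and write $S_Z=S_{\om_Z}$. For $q=n-k\geq1$ we consider the total space of $N=(\cL^{-1})^{\oplus q}$, and on it the functions
\[
y=|\xi|^2,\qquad x=\eps^2+y,\qquad \nu=\frac yx=1-\frac{\eps^2}{\eps^2+|\xi|^2}\in[0,1).
\]
We identify $Z$ with the zero section and omit pull-backs from the notation.

\begin{definition}\label{def:conic}
Assume that
\begin{equation}\label{H}
S_Z\leq qk\ \text{ on }Z,\qquad \fint_ZS_Z\leq-q(q-1),
\end{equation}
and that an open subset $U$ of the compact connected manifold $X$ is biholomorphically identified with $\{y<6\}\subset N$. A smooth real $(1,1)$-form $\om_0$ on $X$ is said to be \emph{conic} if:
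\begin{itemize}
\item[(a)] $\om_0>0$ on $X\setminus Z$, $\pa\bar\pa\om_0^{n-1}=0$ on $X$, and $\om_0=\ddb y$ on $U$;
\item[(b)] there is a smooth closed real $(1,1)$-form $\beta$ on $X$ such that $\beta=\om_Z$ on $U$ and $d\om_0=0$ near the support of $\beta$.
\end{itemize}
\end{definition}

It is enough to have $\om_0=c\,\ddb y$, $c>0$, and $\beta=\om_Z$ on some neighborhood of $Z$, because we can multiply $\om_0$ and the metric of $N$ by constants. For small $\eps>0$ the form
\[
\om_\eps=\om_0+\eps^2\beta
\]
is a Gauduchon metric on $X$ (for its positivity on $U$ see the proof of the next lemma). It is K\"ahler if $\om_0$ is closed, and $\Gamma(\om_\eps)\to\Gamma(\om_0)$ as $\eps\to0$.

\begin{lemma}\label{lem:model}
On $U$ the metric $\om_\eps$ satisfies
\begin{equation}\label{scal}
L_{\om_\eps}\log x=\frac{q+(k-1)\nu}x,\qquad S_{\om_\eps}=\frac{S_Z-qk}x-kL_{\om_\eps}\log x .
\end{equation}
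Its volume form is a constant multiple of $x^ky^{q-1}\,dy\,d\lambda$, where $\lambda$ is a probability measure on the unit sphere bundle which projects onto the normalized volume of $\om_Z$. The gradient of $y$ is the radial field $V=y\pa_y$. We have $|V|^2=y$, $\dv V=q+k\nu$, and
\begin{equation}\label{convex}
\tfrac12|\eta|^2\dv V-\langle\nabla_\eta V,\eta\rangle\geq\tfrac12\varpi|\eta|^2,\qquad \varpi:=q-1+\nu,
\end{equation}
for every tangent vector $\eta$.
\end{lemma}

\begin{proof}
Locally $y=e^{\phi(z)}|w|^2$, with $w\in\C^q$ and $\ddb\phi=\om_Z$. Over a given point of $Z$ we may assume that $\phi=0$ and $d\phi=0$. There
\[
\ddb y=y\,\om_Z+i\sum dw_j\wedge d\bar w_j,\qquad \om_\eps=x\,\om_Z+i\sum dw_j\wedge d\bar w_j .
\]
This gives the volume form and the identities $\nabla y=V$, $|V|^2=y$ and $\Delta y=q+k\nu$. The first formula in \eqref{scal} follows. In the coordinates $(z,w)$ the determinant of $\om_\eps$ is $x^ke^{q\phi}\det\om_Z$. Hence
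\[
\Ric(\om_\eps)=\Ric(\om_Z)-q\,\om_Z-k\,\ddb\log x,
\]
which proves the second formula. Since $V$ is real holomorphic and $\om_\eps$ is K\"ahler on $U$, the Hessian of $y$ is of type $(1,1)$. Its eigenvalues are therefore $\frac12$ on vertical vectors and $\frac\nu2$ on horizontal ones, and this implies \eqref{convex}.
\end{proof}

We first show that the vortex pushes the solutions down.

\begin{lemma}\label{lem:down}
If $u\in H^1(U)$ satisfies $-L_{\om_\eps}u+s\geq e^u$ weakly in $U$, then
\[
\operatorname*{ess\,inf}_Uu\leq\log(n-1)-\log\log(1+\eps^{-2}).
\]
\end{lemma}

\begin{proof}
By \eqref{scal} and $\nu\leq1$,
\[
S_{\om_\eps}+nL_{\om_\eps}\log x=\frac{S_Z-qk+q^2+q(k-1)\nu}x\leq\frac{S_Z+q(q-1)}x .
\]
Hence $w=u+\log x$ satisfies
\[
-\Delta w\geq\frac{e^w}x-\frac{S_Z+q(q-1)}{nx}.
\]
Let $\bar w(y)$ be the $\lambda$-average of $w$ on a level set of $y$. It is locally absolutely continuous on $(0,6)$. We test the inequality with functions of $y$ which approximate the characteristic function of a sublevel set. By \eqref{H} and the Jensen inequality we get, for a.e. $y$,
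\[
-x^ky^q\,\bar w'(y)\geq\int_0^ye^{\bar w(\rho)}(\eps^2+\rho)^{k-1}\rho^{q-1}\,d\rho .
\]
In particular $\bar w$ is decreasing. Since $\eps^2+\rho\geq x\rho/y$ for $\rho\leq y$, the right hand side is at least $e^{\bar w(y)}x^{k-1}y^q/(n-1)$. Therefore
\[
\big(e^{-\bar w}\big)'\geq\frac1{(n-1)(\eps^2+y)},
\]
and so $e^{-\bar w(1)}\geq\frac1{n-1}\log(1+\eps^{-2})$. The conclusion follows, as $\operatorname{ess\,inf}u\leq\bar w(1)$.
\end{proof}

For the rest of this section we fix a smooth family of conic forms $\om_0^t$, all with the same $U$ and $\beta$, where $t$ ranges over a compact interval. The letter $\om$ will denote either $\om^t_\eps$, with $\eps\leq 1$ small, or, when $q\geq2$, any Hermitian metric in a sufficiently small $C^2$-neighborhood of $\om_\eps^t$. The size of this neighborhood may depend on $t$ and $\eps$.

By \eqref{H} and Lemma \ref{lem:model}, on $\{y\leq5\}$ we have
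\begin{equation}\label{robust}
\begin{gathered}
-C/x\leq s<0,\qquad |b|\leq1,\qquad |V|^2\leq2y,\qquad |\dv V|\leq2n,\\
\tfrac12|\eta|^2\dv V-\langle\nabla_\eta V,\eta\rangle-|b||V||\eta|^2\geq\tfrac13\varpi|\eta|^2 .
\end{gathered}
\end{equation}
Indeed $b=0$ there when $\om=\om_\eps^t$. If $q\geq2$ then $\varpi\geq1$, so the inequalities persist under small perturbations.

For $0<a\leq5$ let $X_a=X\setminus\{y<a\}$. On $X_a$ the geometry of $\om$, and $b$ and $s$, are bounded in terms of $a$ only. Hence section \ref{sec2} applies there to the solutions of \eqref{CY}, with $d=2n$. Given such a solution we set
\[
m=\int_Xe^u,\qquad \mu=\min_Xu,\qquad v=u-\mu\geq0 .
\]
The constants below do not depend on $t$, $\eps$, $\om$ or $u$.

At a minimum point of $u$ we have $s\geq e^u>0$, so this point lies in $X_5$. Moreover $-L_\om v\geq-C$ on $X$, and $X\setminus Z$ is connected. The weak Harnack inequality (\cite[Theorem 8.18]{GT}), applied along chains of balls, therefore gives
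\begin{equation}\label{L1}
\int_{X_a}v\leq C_a .
\end{equation}

\begin{lemma}[Pohozaev inequality at the vortex]\label{lem:poho}
If $m\leq1$, then
\[
\int_{\{y\leq4\}}\varpi|\nabla u|^2\leq C+C\int_{X_4}|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi(y)\in[0,1]$ be equal to $1$ for $y\leq4$ and to $0$ for $y\geq5$. We integrate \eqref{poho} with $Y=\chi V$. Since $\Delta u+e^u=s-b\cdot\nabla u$, we infer from \eqref{robust} that
\[
\frac13\int\chi\varpi|\nabla u|^2\leq Cm+C\int_{X_4}|\nabla u|^2+C\int\chi\,\frac{\sqrt y}x\,|\nabla u| .
\]
Now $\sqrt y/x=\nu^{1/2}x^{-1/2}\leq\varpi^{1/2}x^{-1/2}$, and $\int\chi x^{-1}\leq C$ because $k\geq1$. So the last term can be absorbed by the Young inequality.
\end{proof}

\begin{proposition}[Small mass implies bounded energy]\label{prop:energy}
There exist $m_0\in(0,1)$ and $C>0$ such that every solution of \eqref{CY} with $m\leq m_0$ satisfies
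\[
\int_{X_4}|\nabla u|^2+\int_{\{y\leq4\}}\varpi|\nabla u|^2\leq C .
\]
\end{proposition}

\begin{proof}
Let $\Lambda=1+\int_{X_1}|\nabla u|^2$. Since $\varpi\geq\frac12$ for $y\geq1$, Lemma \ref{lem:poho} shows that
\begin{equation}\label{double}
\Lambda\leq C+C\int_{X_4}|\nabla u|^2,
\end{equation}
and also that it is enough to bound $\Lambda$. We decrease $r_0$ so that $B_{r_0}(p)$ is an admissible ball in the interior of $X_1$ for every $p\in X_2$. By \eqref{poincare} and \eqref{L1}, for such $p$ we have
\begin{equation}\label{top}
1+\cE(p,r_0)+M(p,r_0)\leq C\Lambda,\qquad \bar u(p,r_0)\leq\mu+C\Lambda .
\end{equation}
Note also that $\mu\leq C$, because $m\leq1$.

If $e^u\leq16r_0^{-2}$ on $X_2$, then $L_\om v$ is bounded there. By \eqref{L1} and interior estimates $|\nabla u|\leq C$ on $X_4$, and we are done. Otherwise Lemma \ref{lem:peak} and \eqref{top} give
\begin{equation}\label{mulow}
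\mu\geq-C\Lambda .
\end{equation}
We treat this case in three steps.

\medskip

\noindent{\bf STEP 1.} Let $B\geq1$ be a constant to be chosen, and let $r_*=r_0e^{-B\Lambda}$. We call $p\in X_4$ good if $M(p,\rho)\leq1/B$ for all $\rho\in[r_*,r_0]$. At a good point $\int_{r_*}^{r_0}M(p,\rho)\,d\rho/\rho\leq\Lambda$. Therefore \eqref{m1}, \eqref{m2} and \eqref{top} yield
\[
\bar u(p,r_*)+C_1\big(1+\cE(p,r_*)\big)\leq C_2\Lambda,
\]
with $C_2\geq1$ independent of $B$. We now fix $B=C_2$. Then $2\log r_*<-C_2\Lambda$, so the conclusion of Lemma \ref{lem:peak} fails on $B_{r_*}(p)$. Hence $e^{u(p)}<16r_*^{-2}$. In view of \eqref{mulow},
\begin{equation}\label{good}
v(p)\leq T:=C_3\Lambda\quad\text{at every good point }p.
\end{equation}

\medskip

\noindent{\bf STEP 2.} If $p\in X_4$ is not good, there is $r_p\in[r_*,r_0]$ such that
\[
r_p^{d-2}\leq B\int_{B_{r_p}(p)}e^u .
\]
In particular $5r_p\leq r_0$ if $m_0$ is small. By \eqref{m1},
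\[
\cE(p,5r_p)\leq C\Lambda+C\log(r_0/r_*)\leq C\Lambda .
\]
By the Vitali lemma we can select disjoint balls $B_{r_{p_i}}(p_i)$ whose fivefold enlargements cover all the points of $X_4$ which are not good. Thus \eqref{good} implies
\begin{equation}\label{high}
\int_{X_4\cap\{v>T\}}|\nabla u|^2\leq C\Lambda\sum_ir_{p_i}^{d-2}\leq Cm\Lambda .
\end{equation}

\medskip

\noindent{\bf STEP 3.} We test \eqref{CY} with $\zeta\min\{v,T\}$, where $\zeta$ is a cut-off function supported in $X_3$ and equal to $1$ on $X_4$. This gives
\[
\int_{X_4\cap\{v\leq T\}}|\nabla u|^2\leq Tm+C\int_{X_3}v\,(1+|\nabla u|).
\]
By \eqref{L1} and the Gagliardo--Nirenberg inequality, $\|v\|_{L^2(X_3)}\leq C\Lambda^{\frac d{2d+4}}$. Together with \eqref{double} and \eqref{high}, we arrive at
\[
\Lambda\leq Cm\Lambda+C\Lambda^{\frac{d+1}{d+2}} .
\]
If $Cm_0\leq\frac12$, this shows that $\Lambda\leq C$.
\end{proof}

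We can now prove the main analytical result.

\begin{theorem}[No solutions below the minimal mass]\label{thm:non}
Let $t$ be such that $0<\Gamma(\om_0^t)<m_0/2$. Then, for all small $\eps>0$, no metric conformal to $\om^t_\eps$ has constant Chern scalar curvature. If $q\geq2$, the same holds for all Hermitian metrics in a $C^2$-neighborhood of $\om_\eps^t$.
\end{theorem}

\begin{proof}
Put $\gamma=\Gamma(\om_0^t)$ and suppose that $-L_\om u+s=ce^u$ for some $c\in\R$. Let $\varphi$ be the positive function of mean one such that $\varphi^{1/(n-1)}\om$ is Gauduchon, that is $L_\om^*\varphi=0$. Then $c\int e^u\varphi=\int s\varphi$. We have $\varphi=1$ if $\om=\om_\eps^t$. By the Harnack inequality, elliptic estimates and uniqueness, $\varphi\to1$ uniformly as $\om\to\om_\eps^t$ in $C^2$. So, for $\eps$ small and $\om$ close to $\om_\eps^t$, we have $c>0$. Adding a constant to $u$ we obtain a solution of \eqref{CY} with
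\[
\gamma/2\leq m\leq2\gamma<m_0 ,
\]
to which Proposition \ref{prop:energy} applies.

\medskip

\noindent{\bf CLAIM.} For $\eps$ small we have $\mu\geq-C_\gamma$, where $C_\gamma$ does not depend on $\eps$, $\om$ or $u$.

\smallskip

Let $\eps^2\leq a\leq1$, and let $\zeta$ be a function of $y/a$ equal to $1$ for $y\leq a$ and to $0$ for $y\geq2a$. We have $|\nabla\zeta|^2\leq C/a$, the set $\{y\leq2a\}$ has volume at most $Ca^n$, and $\varpi\geq\frac15$ for $y\geq a/4$. Recall that $s<0$ on the support of $\zeta$, and that either $b=0$ or $\varpi\geq1$ there. Hence, by Proposition \ref{prop:energy},
\[
\int_{\{y\leq a\}}e^u\leq\int\big(|\nabla\zeta|+\zeta|b|\big)|\nabla u|\leq Ca^{\frac{n-1}2}.
\]
We fix $a=a(\gamma)$ so that the right hand side is at most $\gamma/4$. Then, as soon as $\eps^2\leq a$,
\begin{equation}\label{outside}
\int_{X_a}e^u\geq\gamma/4,\qquad \int_{X_{a/4}}|\nabla u|^2\leq C.
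\end{equation}
Choose $r_a>0$ such that the balls $B_{r_a}(p)$, $p\in X_{a/2}$, are admissible in the interior of $X_{a/4}$. Suppose that $e^{u(p)}\geq16r_a^{-2}$ at some such $p$. Then Lemma \ref{lem:peak}, together with \eqref{poincare}, \eqref{L1} and \eqref{outside}, gives $\mu\geq-C_a$. Otherwise $L_\om v$ is bounded on $X_{a/2}$, so that $v\leq C_a$ on $X_a$ by \eqref{L1}. In this case \eqref{outside} gives $\gamma/4\leq C_ae^\mu$. The claim is proved.

\medskip

Now take $\eps$ so small that $\log(n-1)-\log\log(1+\eps^{-2})<-C_\gamma$. For $\om=\om_\eps^t$ the claim contradicts Lemma \ref{lem:down}, and the first assertion follows.

Let $q\geq2$, keep $\eps$ fixed, and suppose that some metrics $\om_j\to\om_\eps^t$ in $C^2$ admit solutions $u_j$ of \eqref{CY}. Since $\varpi\geq1$, the gradients $\nabla u_j$ are bounded in $L^2(X)$. Moreover $u_j\geq-C_\gamma$ and $\int e^{u_j}\leq1$. So a subsequence converges, weakly in $H^1(X)$ and a.e., to some $u\geq-C_\gamma$. By the Fatou lemma $-L_{\om_\eps^t}u+s\geq e^u$ weakly, again contradicting Lemma \ref{lem:down}.
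\end{proof}

\section{Degree and non existence of solutions: projective examples}\label{sec4}

To apply Theorem \ref{thm:non} we must bring the degree down to zero along a compact family of conic forms. Blowing up a ball of radius $r$ uses a volume of order $r^{2n}$ and lowers the degree by an amount of order $r^{2n-2}$. So we blow up many small balls.

\begin{lemma}\label{lem:points}
Let $\om$ be a real $(1,1)$-form on a complex manifold $X$ of dimension $n\geq2$, which is K\"ahler near a coordinate ball $\{|z|\leq2\}$. Let $J\geq1$ and let $\cP\subset\{|z|<1\}$ be a finite set of points at mutual distance at least $1/J$. Fix a cut-off function $\chi$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac13,\infty)$. On the blow-up of $X$ at $\cP$, let $\theta$ be the smooth extension of
\[
\ddb\sum_{p\in\cP}\chi(J|z-p|)\log\big(J^2|z-p|^2\big).
\]
Then $\om+t\theta$ is K\"ahler over the ball for $0<t\leq cJ^{-2}$, where $c>0$ does not depend on $J$ or $\cP$. If $X$ is compact and $\pa\bar\pa\om^{n-1}=0$, then
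\begin{equation}\label{drop}
\Gamma(\om+t\theta)=\Gamma(\om)-c_n'\,|\cP|\,t^{n-1},\qquad c_n'>0 .
\end{equation}
\end{lemma}

\begin{proof}
Near the exceptional divisor $E_p$ the form $\theta$ is the pull-back of the Fubini--Study form of $\PP^{n-1}$, so $\om+t\theta>0$ there. Elsewhere $\theta\geq-CJ^2\om$. This proves the first assertion.

Take a Hermitian metric on $X$ which is Euclidean on the ball, so that its Ricci form $\Ric$ vanishes on the support of $\theta$. The Jacobian of the blow-down map vanishes to order $n-1$ along each $E_p$. By the Poincar\'e--Lelong formula, a Ricci form of the blow-up differs from $\Ric-2\pi(n-1)\sum[E_p]$ by a $\pa\bar\pa$-exact current. Since $\int_{E_p}(\om+t\theta)^{n-1}=(2\pi t)^{n-1}$, we obtain \eqref{drop}.
\end{proof}

\begin{proposition}\label{prop:tune}
Suppose that $X$ carries a conic form $\om_0$ with $\Gamma(\om_0)>0$. Then a blow-up of $X$ at finitely many points carries a Hermitian metric which is not conformal to any metric of constant Chern scalar curvature. This metric is K\"ahler if $\om_0$ is closed. If $q\geq2$, all the metrics $C^2$-close to it have the same non existence property.
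\end{proposition}

\begin{proof}
By Definition \ref{def:conic}(b), $\om_0$ is K\"ahler near some closed coordinate ball in $X\setminus\overline U$. We apply Lemma \ref{lem:points} there, with $\cP$ a grid of at least $c''J^{2n}$ points. For $t=cJ^{-2}$ the last term in \eqref{drop} is of order $J^2$. So we can fix $J$ such that $\Gamma(\om_0+t_*\theta)=0$ for some $t_*\in(0,cJ^{-2})$.

The forms $\om_0^t=\om_0+t\theta$, $t\in[t_*/2,t_*]$, are conic with the same $U$ and $\beta$. Let $m_0$ be the constant of this family. For $t<t_*$ close to $t_*$ we have $0<\Gamma(\om_0^t)<m_0/2$, and Theorem \ref{thm:non} applies.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:main}]
Let $Z$ be a curve of genus $\gen$ and let $\cL$ be a line bundle of degree $\ell\geq1$, where
\begin{equation}\label{range}
(n-1)(n-2)\ell\leq2\gen-2<(n-1)^2\ell .
\end{equation}
For instance we may take $\ell=1$ and $2\gen-2=(n-1)(n-2)$. Here $k=1$ and $q=n-1$. We choose the metric of $\cL$ so that $\om_Z$ has constant curvature. Then $S_Z=(2-2\gen)/\ell$, and \eqref{H} follows from the first inequality in \eqref{range}.

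Let $X_0=\PP(N\oplus\cO)$ be the projective completion of $N$, and let $H=\PP(N)=Z\times\PP^{n-2}$ be the divisor at infinity. The form $\ddb\log(1+y)$ extends smoothly to $X_0$ as a curvature form of $\cO(H)$. It is the Fubini--Study form on the fibers and $\frac y{1+y}\om_Z$ on the horizontal spaces, so it is positive off $Z$.

On $\{y<1\}$ we replace the potential $\log(1+y)$ by its regularized maximum (\cite[Lemma I.5.18]{De}) with $(1+y)/4$. The first function is the larger one near $y=1$, and the second near $y=0$. Up to constant factors we obtain a closed conic form $\om_0$, with $\beta=\om_Z$. Its degree is a positive multiple of $c_1(X_0)\cdot H^{n-1}$. Since $\cO(H)|_H=\cL\boxtimes\cO(1)$, the adjunction formula gives
\[
c_1(X_0)\cdot H^{n-1}=H^n+c_1(H)\cdot(H|_H)^{n-2}=(n-1)\ell+(2-2\gen)+(n-1)(n-2)\ell .
\]
This is positive by the second inequality in \eqref{range}. The theorem follows from Proposition \ref{prop:tune}, because $q\geq2$ when $n\geq3$.
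\end{proof}

\section{The canonical bundle and non existence of solutions: the general case}\label{sec5}

In dimension at least three a vortex can be created by blow-ups over a single point.

\begin{lemma}[A local vortex]\label{lem:local}
Let $n\geq3$. There exist a blow-up $W$ of $\C^n$, with centers lying over the origin, and a pair $(Z,\cL)$ satisfying \eqref{H} with $q=1$, such that:
\begin{itemize}
\item[(i)] the total space $N$ of $\cL^{-1}$ is an open subset of $W$, and $Z$ lies over the origin;
\item[(ii)] $W$ carries a smooth closed $(1,1)$-form $\om_W$ which is positive off $Z$, Euclidean outside a compact set, and equal to $\ddb y$ near $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf STEP 1.} Let $W_1$ be the blow-up of the origin, that is the total space of $\cO(-1)$ over $E=\PP^{n-1}$. By Lemma \ref{lem:points} it has a K\"ahler form $\om_1$ which is Euclidean outside a compact set.

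Take a coordinate ball of $W_1$ in which $E=\{z_n=0\}$. Apply Lemma \ref{lem:points} with $t=cJ^{-2}$ to a grid $\cP\subset E$ of at least $c''J^{2n-2}$ points. We get a K\"ahler manifold $(W_2,\om_2)$. Let $Z\subset W_2$ be the strict transform of $E$, which is the blow-up of $\PP^{n-1}$ at $\cP$. The form $\om_2|_Z$ is obtained from $\om_1|_E$ by the same construction in dimension $n-1\geq2$. Thus, by \eqref{drop},
\[
\Gamma(\om_2|_Z)=\Gamma(\om_1|_E)-c'_{n-1}|\cP|\,(cJ^{-2})^{n-2}<0
\]
for $J$ large. We fix such a $J$.

\medskip

\noindent{\bf STEP 2.} The line bundle of each compact divisor of $W_2$ has a compactly supported curvature form. Let $\mathcal V$ be the span of such forms, one for each component of the exceptional set of $W_2\to\C^n$. The restriction map $\mathcal V\to H^2(Z,\R)$ is onto, since its image contains the hyperplane class and the classes of the exceptional divisors of $Z$. Adding a small element of $\mathcal V$ to $\om_2$, we may therefore assume that $[\om_2|_Z]/2\pi$ is rational, while still $\Gamma(\om_2|_Z)<0$.

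For a large and divisible integer $j$, the form $\om_Z=j\,\om_2|_Z$ is the curvature form of a Hermitian line bundle $\cL$. Its scalar curvature is $O(1/j)$ and has negative mean, so \eqref{H} holds with $q=1$. We may also assume that $\cL\otimes N_2$ is very ample, where $N_2$ is the normal bundle of $Z$ in $W_2$.

Let $D\subset Z$ be a smooth divisor in $|\cL\otimes N_2|$, and let $W$ be the blow-up of $W_2$ along $D$, with exceptional divisor $D'$. The strict transform of $Z$ is isomorphic to $Z$, and we keep the same name for it. By Lemma \ref{lem:linear}, applied twice, it has a neighborhood isomorphic to the total space of $N_2\otimes\cO(-D)=\cL^{-1}$. This is (i). By the same lemma, the scalar action of the unit circle on $\C^n$ lifts to $W$ and acts on $N$ by multiplication in the fibers.

\medskip

\noindent{\bf STEP 3.} Let $\theta_D$ be a compactly supported curvature form of $\cO(-D')$ which is positive on the fibers of $D'\to D$. Then $[\theta_D|_Z]=-2\pi[D]$. Choose $\theta'\in\mathcal V$ with $[\theta'|_Z]=2\pi[D]$. On $W$ the form $\om_2$ is semipositive, and its kernel consists of the vectors tangent to the fibers of $D'\to D$. On these vectors $\theta_D+\theta'$ is positive. Hence
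\[
\hat\om=\om_2+\tau(\theta_D+\theta')
\]
is K\"ahler for small $\tau>0$. It is Euclidean outside a compact set and $[\hat\om|_Z]=j^{-1}[\om_Z]$. These properties are preserved by averaging over the circle, so we may assume that $\hat\om$ is invariant.

By Lemma \ref{lem:ddbar} and the $\pa\bar\pa$-lemma on $Z$, we have $\hat\om=j^{-1}\om_Z+\ddb f$ on $N$, with $f$ smooth. Since $\om_Z=\ddb\log y$ on $N\setminus Z$, there we have
\[
\hat\om=\ddb\psi,\qquad \psi=j^{-1}\log y+f .
\]
On $\{y<1\}$ we replace $\psi$ by the regularized maximum of $\psi$ and $y-C$. For $C$ large this function equals $\psi$ near $y=1$. It equals $y-C$ near $Z$, because $\psi\to-\infty$ there, and it is strictly plurisubharmonic off $Z$. This defines $\om_W$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:bim}]
The canonical bundle of a blow-up is the pull-back of $K_X$ twisted by an effective divisor. So if $K_X$ is pseudoeffective, the same is true on every blow-up. By \eqref{lamari} all the degrees are then non positive, and (ii) is the existence theorem of \cite{ACS}. We now assume that $K_X$ is not pseudoeffective and show that (ii) fails.

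\medskip

\noindent{\bf CASE} $n\geq3$. By \eqref{lamari} there is a Gauduchon metric $\om$ with $\Gamma(\om)>0$. We take it to be K\"ahler if $X$ has a K\"ahler metric of positive total scalar curvature. By Lemma \ref{lem:flat} we may assume that $\om$ is Euclidean in some coordinates $z$ near a point $p$.

For small $\delta>0$ we perform over $p$ the blow-ups of Lemma \ref{lem:local}, in the coordinates $z/\delta$,and we replace $\om$ by $\delta^2\om_W$ in the coordinate neighborhood. We obtain a form $\om_0$ on a blow-up of $X$. Let $\beta$ be the smooth extension of $\ddb(\chi(y)\log y)$, where $\chi$ is a cut-off function equal to $1$ near $Z$ and supported close to $Z$. With this $\beta$ the form $\om_0$ is conic, up to constant factors, and it is closed if $\om$ is.

We compute its degree by \eqref{degree}, using a reference metric which is Euclidean on the coordinate ball except on the rescaled copy of a fixed compact subset of $W$. This gives
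\[
\Gamma(\om_0)=\Gamma(\om)+C_W\,\delta^{2n-2},
\]
with $C_W\in\R$ independent of $\delta$. So $\Gamma(\om_0)>0$ for $\delta$ small, and Proposition \ref{prop:tune} concludes the proof.

\medskip

\noindent{\bf CASE} $n=2$. Here $X$ is a K\"ahler surface of Kodaira dimension $-\infty$ which is not rational. By the Enriques--Kodaira classification it is birational to $Z\times\PP^1$, where $Z$ is a curve of genus $\gen\geq1$. Let $X'$ be a common blow-up of $X$ and $Z\times\PP^1$, and let $\Sigma\subset Z\times\PP^1$ be the finite set over which $X'\to Z\times\PP^1$ is not an isomorphism.

We may assume that the section $Z\times\{0\}$ misses $\Sigma$. On this section we choose $\ell=2\gen-1$ points $p_i$ whose fibers miss $\Sigma$, and we let $X''$ be the blow-up of $X'$ at these points. The elementary transformations of $Z\times\PP^1$ at the $p_i$ produce $X_0=\PP(\cL^{-1}\oplus\cO)$, with $\cL=\cO(\sum p_i)$. The curves which they contract do not meet the strict transform of $Z\times\{0\}$. Hence $X''$ is obtained from $X_0$ by successively blowing up points off the zero section.

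Since \eqref{range} holds, the proof of Theorem \ref{thm:main} provides a closed conic form of positive degree on $X_0$. By Lemma \ref{lem:points}, used with one point at a time and with $t$ small, the same is true on $X''$. Proposition \ref{prop:tune} now gives a K\"ahler counterexample on a blow-up of $X$.
\end{proof}

\section{Appendix}

The following facts are standard. We include their short proofs.

\subsection{Making a metric Euclidean near a point}

\begin{lemma}\label{lem:flat}
Let $\om$ be a Gauduchon (respectively K\"ahler) metric on $X$ and let $p\in X$. There is a Gauduchon (respectively K\"ahler) metric of the same degree which is Euclidean in holomorphic coordinates near $p$.
\end{lemma}

\begin{proof}
Take coordinates centered at $p$ in which $\om(p)$ equals the Euclidean form $\om_e$. Let $\chi_r$ be a cut-off function at scale $r$, equal to $1$ near $p$. In the K\"ahler case $\om-\om_e=\ddb f$ with $f=O(|z|^3)$, and $\om-\ddb(\chi_rf)$ is the required metric for small $r$.

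In the Gauduchon case let $\Theta=\om^{n-1}-\om_e^{n-1}$. The $(n,n-1)$-form $\pa\Theta$ is $\bar\pa$-closed. By the Dolbeault lemma and its conjugate, locally $\pa\Theta=\bar\pa\pa\eta_1$, and then $\Theta+\bar\pa\eta_1=\pa\eta_2$. Taking real parts, $\Theta=\pa\eta+\bar\pa\bar\eta$ for a form $\eta$ of type $(n-2,n-1)$. Since $\Theta(p)=0$, we can subtract from $\eta$ its first order Taylor polynomial, so that $\eta=O(|z|^2)$. The form
\[
\om^{n-1}-\pa(\chi_r\eta)-\bar\pa(\chi_r\bar\eta)=\om^{n-1}+O(r)
\]
is $\pa\bar\pa$-closed, equals $\om_e^{n-1}$ near $p$, and is positive for small $r$. A positive $(n-1,n-1)$-form is the $(n-1)$-th power of a unique Hermitian metric (\cite{Mi}). By the Stokes theorem the degree is unchanged.
\end{proof}

\subsection{Total spaces of line bundles}

\begin{lemma}\label{lem:linear}
Let $N\to Y$ be a holomorphic line bundle and let $D\subset Y$ be a submanifold. Let $Y'$ be the blow-up of $Y$ along $D$, with exceptional divisor $E$ (so that $Y'=Y$ and $E=D$ if $D$ is a divisor). Then the total space of $N\otimes\cO(-E)\to Y'$ is an open subset of the blow-up of $N$ along $D$. Its zero section is the strict transform of $Y$, and the inclusion commutes with the scalar multiplication.
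\end{lemma}

\begin{proof}
Let $D=\{z_1=\dots=z_j=0\}$ locally, and let $w$ be a fiber coordinate. The $i$-th chart of the blow-up of $N$, $i\leq j$, consists of the $i$-th chart of $Y'$ together with the coordinate $w/z_i$. Since $z_i$ is a local equation of $E$, the function $w/z_i$ is a fiber coordinate on $N\otimes\cO(-E)$. The union of these charts is the required open set.
\end{proof}

\begin{lemma}\label{lem:ddbar}
Let $\pi:N\to Z$ be a holomorphic line bundle. Let $\om$ be a closed real $(1,1)$-form on $N$ which is invariant under the unit circle. Then $\om=\pi^*(\om|_Z)+\ddb f$ for some $f\in C^\infty(N)$.
\end{lemma}

\begin{proof}
Let $Y$ be the real Euler field, so that $\mathsf JY$ generates the circle action, where $\mathsf J$ is the complex structure. The $1$-form $\iota_{\mathsf JY}\om$ is closed and vanishes along $Z$. Hence it is the differential of a function vanishing on $Z$. Since $\om$ is of type $(1,1)$, a constant multiple $h$ of this function satisfies $d\iota_Y\om=\ddb h$. Let $\Phi_\tau(\xi)=\tau\xi$. By the Cartan formula,
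\[
\om-\pi^*(\om|_Z)=\int_0^1\Phi_\tau^*(d\iota_Y\om)\,\frac{d\tau}\tau=\ddb\int_0^1h(\tau\xi)\,\frac{d\tau}\tau .
\]
The last integral is smooth because $h=0$ on $Z$.
\end{proof}

\end{document}
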